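\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\oK}{\overline{K}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Stably rational forms of rational varieties}
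\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k'/k$ be a separable quadratic extension of fields. For every $n\geq 3$, we construct smooth projective $n$-folds $X$ over $k$ such that $X_{k'}$ and $X\times\bP^2$ are rational, although $X$ is not rational, and not even ruled, over~$k$. When $k=\R$, their real locus can be taken diffeomorphic to that of $\bP^2\times\bP^{n-2}$. The obstruction is a bound for the height of a fibration into quartic del Pezzo surfaces, which holds in all dimensions and characteristics.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field $k$ is \emph{stably $k$-rational} if $X\times\bP^r_k$ is $k$-rational for some~$r$. Such a variety is $k$-unirational, and it cannot be told apart from projective space by its Brauer group, its unramified cohomology or its zero-cycles. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS} showed that it may nevertheless fail to be $k$-rational.

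A variety may also fail to be $k$-rational for arithmetic reasons only, that is, while being rational over $\overline k$. Benoist and Wittenberg \cite{BW1} used intermediate Jacobians to construct $k$-unirational threefolds of this kind over every field with a separable quadratic extension. We prove that, over the same fields, the two phenomena occur simultaneously, and in every dimension $\geq 3$.

\begin{thm}[\S\S\ref{secbase}--\ref{secimperfect}]
\label{main}
Let $k'/k$ be a separable quadratic extension of fields, and let $n\geq 3$. There exist smooth projective geometrically connected varieties $X$ of dimension $n$ over $k$, lying in infinitely many birational classes, such that:
\begin{enumerate}[(i)]
\item $X_{k'}$ is $k'$-rational;
\item $X\times\bP^2_k$ is $k$-rational;
\item $X$ is not $k$-ruled, and in particular not $k$-rational.
\end{enumerate}
\end{thm}

The range of dimensions is optimal if $k$ is the field of real numbers or a finite field. Over these fields, stably rational surfaces are rational, by Comessatti \cite{Com} and Colliot-Th\'el\`ene \cite{CT} respectively.

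\vspace{1em}

Over the reals, \cite[Theorem 1.3]{BW1} provides an irrational threefold that is $\C$-rational and $\R$-unirational, whose real locus is diffeomorphic to $(\bP^1\times\bP^2)(\R)$, and whose unramified cohomology is trivial. We extend this theorem to all dimensions, and replace the vanishing of one family of stable invariants by stable rationality itself.

\begin{thm}[Section \ref{secreal}]
\label{mainreal}
For every $n\geq 3$, there exists a smooth projective variety $X$ of dimension $n$ over $\R$ that is $\C$-rational and not $\R$-ruled, such that $X\times\bP^2_\R$ is $\R$-rational and $X(\R)$ is diffeomorphic to $(\bP^2\times\bP^{n-2})(\R)$.
\end{thm}

By \cite[Proposition 4.2]{BW1}, all the unramified cohomology groups of $X$ are trivial.

In dimension $3$, much has been done since \cite{BW1}. Torsors under intermediate Jacobians give further obstructions \cite{HT,BW2}, and Benoist and Pirutka \cite{BP} applied birational rigidity to real conic bundle threefolds. A stably rational example in this dimension can even be obtained by juxtaposing known results: the real threefold $\{s^2+t^2=x^3+y^4+1\}$ is $\C$-rational and irrational by \cite[Corollary~3.6]{BW1}, and it is stably rational by \cite{BCSS}, as its right-hand side has discriminant $-27(y^4+1)^2$ with respect to~$x$.

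To our knowledge, Theorems \ref{main} and \ref{mainreal} are new for every $n\geq 4$, where intermediate Jacobians give no obstruction to rationality. The specialization method detects stable irrationality (see \cite{CTPS} for non-archimedean real closed fields), so it cannot be used either. Stably rational irrational complex fourfolds were recently found by means of quantum cohomology \cite{CKPZ,GX}, but their irrationality is geometric.

\vspace{1em}

Our varieties are fibered over a rational base $B$ of dimension $n-2$. The generic fiber is birational to a quartic del Pezzo surface $Y$ of Picard rank one over $k(B)$. In characteristic $0$, the stable rationality of the surfaces that we use is a case of a theorem of Tschinkel and Zhang \cite{TZ}. We give a direct proof, valid in any characteristic, in Proposition \ref{rat}. It follows the torsor method of \cite{BCSS} and, like that of \cite{TZ}, it uses a projection from a rational point of the torsor. Two extra variables suffice, as in Shepherd-Barron's refinement \cite{SB} of \cite{BCSS}.

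The main point is to prove that $X$ is not ruled. Theorem \ref{height} bounds the variation of the moduli of $Y$ along a covering family of curves on $X$ in terms of the relative canonical degree of these curves. Its proof is modelled on that of Sarkisov's theorem on conic bundles \cite{Sar} (see also \cite[\S 8]{Puk}), which does not apply here because the discriminants are too small on the fibers. We construct pluricanonical forms by pairing up points on projective lines, twice in succession. This uses the classical invariants of points on a line, and is an explicit variant of Kawamata's canonical bundle formula in genus $0$ \cite{Kaw}. The Galois action on $Y$ is chosen so that the argument is not affected by wild ramification.

We do not know whether $X\times\bP^1_k$ is $k$-rational. We prove nothing over fields without a separable quadratic extension, and we do not decide whether the particular threefold of \cite[Theorem 1.3]{BW1} is stably rational.

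\subsection*{Notation and conventions}

The field $k$ is perfect, except in \S\ref{secimperfect}. A variety is \emph{$k$-ruled} if it is birational to $Z\times\bP^1_k$ for some variety $Z$ over $k$. A \emph{function field} is a finitely generated extension of $k$. Valuations are trivial on $k$ and have value group $\Z$ unless otherwise stated. We write $K^{\perf}$ for the perfect closure of a field~$K$, and $\Theta_P$ for the coefficient of a $\Q$-divisor $\Theta$ on a curve at a point $P$. A \emph{cross-ratio} of four distinct points on a projective line is their cross-ratio in any order.

\section{Heights of quartic del Pezzo fibrations}

\subsection{Relative differential forms}

A valuation $w$ of a function field $L$ is \emph{divisorial} if it is the order of vanishing along a prime divisor of a smooth variety with function field $L$. Equivalently, the transcendence degree of its residue field is one less than that of $L$ \cite[Lemma 2.45]{KM}. The restriction of $w$ to a subfield $K\supset k$ is then either trivial or of the form $ev$, with $v$ divisorial and $e\geq 1$. In the first case we set $e=0$, and we omit the terms in which $e$ appears.

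If $L/K$ is separable, a \emph{form of weight $r$ on $L/K$} is an element of $(\det\Omega_{L/K})^{\otimes r}$. The order along $w$ of a form on $L/k$ has its usual meaning. For a form $\alpha$ of weight~$r$ on $L/K$, we set
\begin{equation}
\label{deford}
\ord_w(\alpha):=\ord_w(\alpha\otimes\eta^{r})-re\ord_v(\eta),
\end{equation}
where $\eta$ is any non-zero form of weight $1$ on $K/k$. This order is additive in towers. Namely, if $K\subset F\subset L$, if $w|_F=eu$, and if $\alpha$ and $\zeta$ are forms of the same weight on $L/F$ and on $F/K$, then
\begin{equation}
\label{tower}
\ord_w(\alpha\otimes\zeta)=\ord_w(\alpha)+e\ord_u(\zeta).
\end{equation}

\begin{lem}
\label{basechange}
Let $L/K$ be a regular extension of function fields and let $\alpha$ be a form on $L/K$. Let $K'/K$ be a finite extension, possibly inseparable, and let $w'$ be a divisorial valuation of $L':=L\otimes_KK'$, with $w'|_L=e'w$. Viewing $\alpha$ also as a form on $L'/K'$, one has $\ord_{w'}(\alpha)\leq e'\ord_w(\alpha)$.
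\end{lem}

\begin{proof}
Choose a flat morphism $U\to V$ of smooth varieties inducing $L/K$, such that $w$ is a prime divisor of $U$. The image of this divisor has codimension $\leq 1$. After shrinking, the normalization $V'$ of $V$ in $K'$ is therefore smooth. By (\ref{deford}), $\ord_w(\alpha)$ is the order of $\alpha$ as a rational section of a power of the relative dualizing sheaf $\omega_{U/V}$. The formation of this sheaf commutes with base change to the integral scheme $U\times_VV'$. Let $U'$ be the normalization of $U\times_VV'$. Duality for this finite birational morphism identifies $\omega_{U'/V'}$, on the smooth locus of $U'$, with a subsheaf of the pull-back of $\omega_{U/V}$. The inequality follows.
\end{proof}

Suppose that $L/K$ is regular of transcendence degree $1$. We say that a form of weight $r$ on $L/K$ is \emph{logarithmic} if, after a finite extension of $K$, it is a sum of products of $r$ forms of the shape $df/f$.

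\begin{lem}
\label{loglemma}
If $\alpha$ is logarithmic, then $\ord_w(\alpha)\geq 0$ for every divisorial valuation $w$ of $L$ that is non-trivial on $K$.
\end{lem}

\begin{proof}
By Lemma \ref{basechange}, we may assume that $\alpha=df/f$ with $f\in L^*$. Write $w|_K=ev$. Let $t_1$ be a uniformizer of $v$, and let $t_2,\dots,t_m$ lift a separating transcendence basis of its residue field. The form $\eta=dt_1\wedge\dots\wedge dt_m$ has order $0$ along $v$, and
\[
\frac{df}{f}\wedge\eta=t_1\cdots t_m\,\frac{df}{f}\wedge\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_m}{t_m}.
\]
A wedge product of logarithmic differentials has at most a simple pole along $w$. Since $w(t_1\cdots t_m)\geq 1$, the lemma follows.
\end{proof}

If $a$ and $b$ are distinct points of a projective line with coordinate $z$, we set
\[
\omega_{ab}:=d\log\frac{z-a}{z-b}=\frac{(a-b)\,dz}{(z-a)(z-b)}.
\]
This form does not depend on the coordinate, being characterized by its simple poles at $a$ and $b$ with residues $1$ and $-1$.

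\subsection{Quartic del Pezzo surfaces}

In this paragraph, $K$ is any perfect field. Let $Y$ be a quartic del Pezzo surface over $K$. The surface $Y_{\oK}$ contains sixteen lines, no three of which have a common point. It has ten conic fibrations, each with four singular fibers. Their classes form five \emph{pairs} $\{f,-K_Y-f\}$, and two classes from different pairs have intersection number $1$.

\begin{Def}
A quartic del Pezzo surface is \emph{of type $(3,2)$} if it has Picard rank~$1$ and if $\Gal(\oK/K)$ has orbits of sizes $3$ and $2$ on the five pairs. Its \emph{moduli} are the cross-ratios of the singular fibers of the six conic fibrations whose pair lies in the orbit of size $3$.

A conic bundle over a curve of genus $0$ is \emph{of type $(3,2)$} if it has Picard rank $2$ and if its geometric singular fibers form two orbits, of sizes $3$ and $2$. Its \emph{moduli} are the cross-ratios of the four singular fibers that remain when one member of the orbit of size $3$ is removed.
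\end{Def}

\begin{lem}
\label{links}
Let $Y$ be a quartic del Pezzo surface of type $(3,2)$. Every Mori fiber space birational to $Y$ is a quartic del Pezzo surface or a conic bundle of type $(3,2)$, with the same moduli as $Y$. Any two moduli are related by a Galois conjugation and a homography with coefficients in the prime field.
\end{lem}

\begin{proof}
By Iskovskikh's theorem \cite[Theorems 2.5 and 2.6]{Isk}, birational maps between two-dimensional Mori fiber spaces over a perfect field are compositions of links. Moreover, the links starting from a quartic del Pezzo surface, or from a conic bundle with five singular fibers, are the following:
\begin{itemize}
\item Geiser and Bertini links, whose target is isomorphic to their source;
\item elementary transformations along smooth fibers of the conic bundle;
\item the blow-up of a rational point $y$ of a quartic del Pezzo surface lying on no line, endowed with the conic bundle $\psi$ given by the hyperplane sections that are singular at $y$; and the inverse of such a link.
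\end{itemize}
Only the last kind requires an argument. The singular fibers of $\psi$ correspond bijectively and equivariantly to the five pairs: each is the union of the two conics through $y$ in a pair.

Work over $\oK$. Let $\phi$ be a conic fibration and let $\ell$ be a line that is a section of~$\phi$. Contracting the five lines that meet $\ell$ gives $\bP^2$, in which $\ell$ becomes a conic through five points $p_1,\dots,p_5$ indexed by the pairs. The map $\phi$ is the projection from one of them, say $p_i$. Its singular fibers are therefore projectively equivalent to the four points $(p_j)_{j\neq i}$ of $\ell$. The line $\ell$ is also a section of $\psi$. It meets the $j$-th singular fiber of $\psi$ at the residual intersection point of the conic $\ell$ with the line $yp_j$. Taking this residual point is an automorphism of $\ell$. Hence the singular fibers of $\phi$ are projectively equivalent to those of $\psi$ other than the $i$-th, and the link preserves the moduli.

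Applying this to any geometric point $y$ outside the lines shows that both fibrations in a pair have the same cross-ratios. The last assertion follows.
\end{proof}

\begin{lem}
\label{mass}
Let $Y$ be a quartic del Pezzo surface of type $(3,2)$, and let $\phi$ be a conic fibration whose pair lies in the orbit of size $3$. A singular fiber of $\phi$ carries at most half of the degree of any Galois-invariant effective zero-cycle on $Y_{\oK}$.
\end{lem}

\begin{proof}
We may assume that the zero-cycle is an orbit $O$. The sum of an orbit of lines is a multiple of $-K_Y$, so the cardinality $s$ of this orbit is divisible by $4$. Each of its lines contains a proportion $\nu/s$ of $O$, where $\nu\leq 2$ is the number of lines of the orbit through a point of $O$.

Let $\ell+\ell'$ be a singular fiber. If $\ell$ and $\ell'$ lie in different orbits, the corresponding integers satisfy $\nu+\nu'\leq 2$, and we are done. We are also done if they lie in a common orbit with $s\geq 8$. Suppose finally that they lie in a common orbit with $s=4$. Its sum is $-K_Y$, so its lines form a quadrilateral. The sums of two adjacent sides then make up a Galois-stable set of two pairs, one of which contains the class of $\phi$. This contradicts the hypothesis.
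\end{proof}

\subsection{The height inequality}
\label{secheight}

Let $K$ be a function field and let $Y$ be a quartic del Pezzo surface over $K$ that is of type $(3,2)$, by which we mean that it is so over $K^{\perf}$. Set $L:=K(Y)$. Fix a subfield $k\subset L_0\subset L$ over which $L$ has transcendence degree~$1$. One should think of $L/L_0$ as the generic member of a family of curves covering the total space.

For a finite extension $L'/L$, let $\sP(L')$ be the set of valuations of $L'$ that are trivial on $L_0$. They are divisorial, and are the closed points of a regular projective curve over $L_0$. We denote their degrees by $\deg w$. The \emph{height} of $a\in L'$ is
\[
h(a):=\frac{1}{[L':L]}\sum_{w\in\sP(L')}\max(0,-w(a))\deg w.
\]
It does not depend on $L'$. It is invariant under conjugation over $L$ and under homographies with coefficients in $k$. By Lemma \ref{links}, all the moduli of $Y$ have the same height. We also set
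\[
\delta_{L/K}:=\sum_{w\in\sP(L)}\ord_w(\alpha)\deg w,
\]
where $\alpha$ is a non-zero form of weight $1$ on $L/K$. This is independent of $\alpha$ by the product formula. We define $\delta_{L/k}$ in the same way. If $L=L_0(\tau)$, then $\delta_{L/k}=-2$.

\begin{thm}
\label{height}
Assume that $k$ is infinite and that some element of $K$ is transcendental over $L_0$. If $\kappa$ is a modulus of $Y$, then $h(\kappa)\leq 48\,\delta_{L/K}$.
\end{thm}

The rest of this section is devoted to the proof, and we keep these hypotheses.

\subsection{The choice of a model}

The first step is the Noether--Fano method for surfaces.

\begin{lem}
\label{model}
There exist a Mori fiber space $Y'$ over $K^{\perf}$ birational to $Y$, an integer $\mu\geq 1$ and effective divisors $D_1$, $D_2$ on $Y'$ with the following properties.
\begin{enumerate}[(i)]
\item If $Y'$ is a del Pezzo surface, then $D_i\equiv-\mu K_{Y'}$. If it is a conic bundle with geometric fiber $f$, then $D_i\equiv-\mu K_{Y'}+af$ for some $a\geq 0$.
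\item Over $\oK$, the divisors $D_1$ and $D_2$ have no common component, no component in a fiber of a conic fibration, and multiplicity $\leq\mu$ at every point.
\item The valuation defined by a component of $(D_i)_{\oK}$ is non-trivial on $L_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V\subset L_0$ be a finite-dimensional $k$-subspace containing $1$ and a transcendence basis of $L_0$. By our hypothesis on $K$, it defines a generically finite rational map on $Y$. Let $\sM$ be the corresponding linear system without fixed part. It is nef and big on every smooth projective model $Y'$ of $Y$ over $K^{\perf}$.

Start from a model on which $\sM$ is base-point free. Let $\mu_0$ be the minimum of $(\sM\cdot C)/(-K_{Y'}\cdot C)$ over the $K_{Y'}$-negative extremal rays. It exists because these ratios lie in $\frac16\Z_{\geq 0}$, and $\sM+\mu_0K_{Y'}$ is nef by the cone theorem. Contract a ray that achieves the minimum. If the contraction is birational, then $\sM$ has multiplicity $\mu_0$ at the images of the contracted curves. Moreover $\sM+\mu_0K_{Y'}$ descends, so that $\mu_0$ does not decrease. Repeating this, we reach a Mori fiber space $Y'$ on which $\sM+\mu_0K_{Y'}$ is nef and trivial on the fibers, and on which all base points of $\sM$ have multiplicity $\leq\mu_0$. Since $\sM$ is big, $\mu_0>0$.

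As $k$ is infinite, $V$ is Zariski dense in $V\otimes_k\oK$, and it makes sense to take general members of $\sM$ defined by elements of $V$. Let $D_1$ and $D_2$ each be a sum of $s$ such members, where $\mu:=s\mu_0$ is a large integer. Then (i) holds. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jou}, the support of a general member is geometrically irreducible. Being big, it does not lie in a fiber. At a base point, $D_i$ has multiplicity $\leq s\mu_0$. Any other point lies on at most two of the members, so the multiplicity of $D_i$ there is bounded independently of $s$. This proves (ii). Finally, if $w$ is a component of the member defined by $g\in V$, then $w(g)>\min_{g'\in V}w(g')$. This proves (iii).
\end{proof}

By Lemma \ref{links}, $Y'$ is of type $(3,2)$ and has the same moduli as $Y$. Set $N:=2\mu$.

\subsection{Forms on a ruled surface}

We now work over $\oK$. Consider a conic fibration $\phi:Y'_{\oK}\to\bP^1$. In the conic bundle case, it is the given one. In the del Pezzo case, it will be chosen below. Let $\Delta\subset\bP^1$ be the reduced divisor over which its fibers are singular. Contracting one line in each singular fiber gives a $\bP^1$-bundle $\pi:S\to\bP^1$. The images $D_1^S$, $D_2^S$ of $D_1$, $D_2$ have degree $N$ on the fibers. They have multiplicity $\mu$ at the images of the contracted lines, hence multiplicity $\leq\mu$ everywhere. It follows that the $\Q$-divisor $\Theta_1:=N^{-2}\pi_*(D_1^S\cdot D_2^S)$ is equal to
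\begin{equation}
\label{theta1}
\Theta_1=\tfrac14\Delta+\Xi,\qquad\text{where }\ \Xi:=N^{-2}\phi_*(D_1\cdot D_2).
\end{equation}

Say that a $\Q$-divisor $\Theta$ on $\bP^1$ is \emph{realized} if there is a non-zero logarithmic form $\alpha$ of some weight $r\geq 1$ on the generic fiber of $\pi$ such that
\[
\dv(\alpha)=r\Big(\pi^*\Theta-\frac1N(D_1^S+D_2^S)\Big)
\]
as a rational section of $\omega_{S/\bP^1}^{\otimes r}$. All realized divisors have the same degree. Taking products of forms shows that their rational convex combinations are realized.

Let $F:=\oK(\bP^1)$. Let $a_1,\dots,a_N$ and $b_1,\dots,b_N$ be the points of $D_1^S$ and $D_2^S$ on the generic fiber over $\overline F$, listed with multiplicity. Given $P\in\bP^1(\oK)$, choose a fiber coordinate $z$ near $P$ such that the point $z=\infty$ of $\pi^{-1}(P)$ lies on neither divisor. Fix an extension $u:\overline F^*\to\Q$ of $\ord_P$. Then $u(a_i)\geq 0$ and $u(b_j)\geq 0$.

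\begin{lem}
\label{realized}
\begin{enumerate}[(i)]
\item The divisor $\Theta_1$ is realized.
\item For any $P$ and any doubly stochastic $N\times N$ matrix $(p_{ij})$, there is an effective realized divisor $\Theta_2$ with $(\Theta_2)_P\leq\frac1N\sum_{i,j}p_{ij}\,u(a_i-b_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $g_1:=\prod(z-a_i)$ and $g_2:=\prod(z-b_j)$. These are equations of $D_1^S$ and $D_2^S$ near $\pi^{-1}(P)$. The logarithmic form $\prod_{i,j}\omega_{a_ib_j}$ is equal to $\mathrm{Res}(g_1,g_2)\,dz^{N^2}/(g_1g_2)^N$, and the order of the resultant at $P$ is the coefficient of $\pi_*(D_1^S\cdot D_2^S)$. As $P$ is arbitrary, this proves (i).

For a permutation $\sigma$ of $\{1,\dots,N\}$, set $d_\sigma:=\prod_i(a_i-b_{\sigma(i)})$, so that
\[
\prod_i\omega_{a_ib_{\sigma(i)}}=d_\sigma\,\frac{dz^N}{g_1g_2}.
\]
Let $e_l$ be the $l$-th elementary symmetric function of the $N!$ elements $d_\sigma$. It is symmetric in the $a_i$ and in the $b_j$, so it lies in $F$. The form $e_l\,(dz^N/g_1g_2)^l$ is logarithmic and independent of $z$. If it is non-zero, it realizes a divisor with coefficient $\ord_P(e_l)/lN\geq 0$ at $P$. This divisor is effective, by the same computation at the other points. The Newton polygon of $\prod_\sigma(X-d_\sigma)$ shows that $\ord_P(e_l)/l=\min_\sigma u(d_\sigma)$ for some $l\geq 1$. Since a doubly stochastic matrix is a convex combination of permutation matrices, this minimum is at most $\sum p_{ij}\,u(a_i-b_j)$.
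\end{proof}

\begin{prop}
\label{key}
For a suitable choice of $\phi$ and $S$, there exist four distinct points $p_1,\dots,p_4\in\bP^1(\oK)$ whose cross-ratios are moduli of $Y$, and a $\Q$-divisor $\Theta$ of degree~$2$ on $\bP^1$, such that:
\begin{enumerate}[(i)]
\item $\Theta\geq\frac1{48}(p_1+\dots+p_4)$;
\item all the coefficients of $\Theta$ are $\leq\frac{23}{24}$;
\item $\Theta\leq\Theta'$ for some realized divisor $\Theta'$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $Y'$ is a conic bundle. Then $\deg\Delta=5$ and $K_{Y'}^2=3$, so $\deg\Xi=\frac34+\frac a\mu\geq\frac34$. Let $\Xi'\leq\Xi$ be the multiple of $\Xi$ that has degree $\frac34$, and set $\Theta:=\frac14\Delta+\Xi'\leq\Theta_1$. The divisor $\Xi'$ is Galois-invariant and no point of $\Delta$ is Galois-fixed. The coefficients of $\Theta$ are therefore $\leq\frac14+\frac38$ on $\Delta$, and $\leq\frac34$ elsewhere. We take for the $p_i$ four suitable points of $\Delta$.

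Suppose now that $Y'$ is a del Pezzo surface. Choose conic fibrations $x$ and $z$ in two different pairs of the orbit of size $3$. The morphism $(x,z):Y'_{\oK}\to S:=\bP^1\times\bP^1$ contracts four lines, one in each singular fiber of $x$ and one in each singular fiber of $z$. We will take $\phi=x$ or $\phi=z$, and $p_1+\dots+p_4=\Delta$. For both choices, $\deg\Xi=1$ and $\deg\Theta_1=2$, because $D_1\cdot D_2=N^2$.

If, for one of the two choices, all the coefficients of $\Xi$ are $\leq\frac12$, then $\Theta:=\Theta_1$ works. Otherwise each of $x$ and $z$ has a fiber that carries more than half of the zero-cycle $D_1\cdot D_2$. We normalize the coordinates so that these fibers are $\{x=0\}$ and $\{z=0\}$, and so that $(0,\infty)$ and $(\infty,0)$ are not on $D_1^S+D_2^S$. By Lemma \ref{mass}, both fibers are smooth in $Y'_{\oK}$. They thus avoid the four blown-up points of $S$.

Consider the formal branches of $D_i^S$ centered on $\{x=0\}$, with their multiplicities, and discard those that pass through the origin and are not tangent to $\{x=0\}$. Let $I_x$ be the total intersection number of the remaining branches of $D_1^S$ with those of $D_2^S$. Define $I_z$ symmetrically. No branch contributes to both numbers, so $I_x+I_z\leq N^2$. Exchanging $x$ and $z$ if necessary, we assume that $I_x\leq N^2/2$. We take $\phi=x$ and let $P$ be the point $x=0$.

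Set $A:=\{i\mid u(a_i)\geq 1\}$ and $B:=\{j\mid u(b_j)\geq 1\}$. These indices correspond to the discarded branches, so that
\[
I_x=\sum_{i\notin A,\ j\notin B}u(a_i-b_j).
\]
The multiplicity of $D_1^S$ at the origin is $\sum_i\min(1,u(a_i))$, and it is at most $\mu$. The same holds for $D_2^S$. Writing $|A|=s\mu$ and $|B|=s'\mu$, we deduce that $s,s'\in[0,1]$ and
\[
\sum_{i\notin A}u(a_i)\leq(1-s)\mu,\qquad\sum_{j\notin B}u(b_j)\leq(1-s')\mu.
\]
Consider the doubly stochastic matrix
\[
p_{ij}:=
\begin{cases}
0&\text{if }i\in A,\ j\in B,\\
1/(N-|B|)&\text{if }i\in A,\ j\notin B,\\
1/(N-|A|)&\text{if }i\notin A,\ j\in B,\\
(N-|A|-|B|)/\big((N-|A|)(N-|B|)\big)&\text{if }i\notin A,\ j\notin B.
\end{cases}
\]
Its last entry is $\leq 1/N$. In the second and third cases, $u(a_i-b_j)$ is equal to $u(b_j)$ and to $u(a_i)$ respectively. Using that $\frac{1-s}{2-s}\leq\frac{2-s}{4}$ on $[0,1]$, we get
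\[
\sum_{i,j}p_{ij}\,u(a_i-b_j)\leq\mu\Big(s\,\frac{1-s'}{2-s'}+s'\,\frac{1-s}{2-s}\Big)+\frac{I_x}{N}\leq\mu\,\frac{s+s'-ss'}{2}+\frac N2\leq\frac{3N}{4}.
\]
By Lemma \ref{realized} (ii), there is an effective realized divisor $\Theta_2$, necessarily of degree~$2$, with $(\Theta_2)_P\leq\frac34$. Set $\Theta:=\frac56\Theta_1+\frac16\Theta_2$. It is realized and $\Theta\geq\frac5{24}\Delta$. Since $P\notin\Delta$, one has $(\Theta_1)_P\leq 1$, hence $\Theta_P\leq\frac56+\frac18=\frac{23}{24}$. At a point $Q\neq P$, one has $\Xi_Q\leq\frac12$, hence $\Theta_Q\leq\frac56\cdot\frac34+\frac16\cdot2=\frac{23}{24}$.
\end{proof}

\subsection{Proof of Theorem \ref{height}}

Apply Proposition \ref{key}, and let $\alpha$ be a logarithmic form of weight $r$ realizing $\Theta'$. After replacing $\alpha$ with a power, we may assume that $48$ divides $r$ and that $r\Theta$ is integral. The effective divisor $r\Theta-\frac r{48}(p_1+\dots+p_4)$ has degree $2s$, where $s:=\frac{23}{24}r$, and its coefficients are $\leq s$. List its points as $q_1,\dots,q_{2s}$, with equal points in consecutive positions. Then $q_i\neq q_{i+s}$ for all $i$. The two forms
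\[
\zeta:=(\omega_{p_1p_2}\omega_{p_3p_4})^{r/48}\prod_{i=1}^s\omega_{q_iq_{i+s}}\quad\text{and}\quad\zeta':=(\omega_{p_1p_3}\omega_{p_2p_4})^{r/48}\prod_{i=1}^s\omega_{q_iq_{i+s}}
\]
on $\bP^1_{\oK}$ are logarithmic, of weight $r$, and have divisor $-r\Theta$. Moreover $\zeta'=\kappa^{r/48}\zeta$, where $\kappa$ is a cross-ratio of the $p_i$, hence a modulus of $Y$.

All these data are defined over a finite extension $K'$ of $K$. Set $L':=L\otimes_KK'=K'(S)$, and consider the form $\gamma:=\alpha\otimes\zeta$ on $L'/K'$. We claim that
\begin{equation}
\label{regular}
\ord_w(\gamma)\geq 0\quad\text{and}\quad\ord_w(\kappa^{r/48}\gamma)\geq 0\qquad\text{for all }w\in\sP(L').
\end{equation}

If $w$ is non-trivial on $K'$, this follows from (\ref{tower}) and from Lemma \ref{loglemma}, applied to $\alpha$ and to $\zeta$ or $\zeta'$.

If $w$ is trivial on $K'$, it is a divisor over the surface $S$, and $w(\kappa)=0$. On $S$, one has $\dv(\gamma)\geq-rD$, where $D:=\frac1N(D_1^S+D_2^S)$ has multiplicity $\leq 1$ at every point. Under the blow-up of a closed point of a regular surface, the order of $\gamma$ along the exceptional curve is at least $r(1-\mathrm{mult}\,D)\geq 0$, and the multiplicities of the strict transform of $D$ remain $\leq 1$. By induction, $\gamma$ has no pole along any divisor over $S$ other than the components of $D$. By Lemma \ref{model} (iii), $w$ is not one of these. This proves (\ref{regular}).

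It follows that $\ord_w(\gamma)\geq\frac r{48}\max(0,-w(\kappa))$ for all $w\in\sP(L')$. Let $\gamma_0$ be a non-zero form of weight $1$ on $L/K$. By the product formula and Lemma \ref{basechange},
\[
\frac r{48}[L':L]\,h(\kappa)\leq\sum_{w\in\sP(L')}\ord_w(\gamma)\deg w=r\sum_{w\in\sP(L')}\ord_w(\gamma_0)\deg w\leq r[L':L]\,\delta_{L/K}.
\]
This completes the proof.\qed

\section{Counterexamples to the Zariski problem}

We now construct a stably rational quartic del Pezzo surface of type $(3,2)$ over $k(t)$, and we apply Theorem \ref{height} to its pull-backs by maps of large degree.

\subsection{A family of quartic del Pezzo surfaces}

Let $\bT:=\bG_m^3/\bG_m\subset\bP^2$, with coordinatewise multiplication and unit $\one=(1,1,1)$. Let $\Lambda\subset\bP^2$ be the line on which the three coordinates add up to $0$. For $\xi\in\bT$ with pairwise distinct coordinates, define
\[
Y_\xi^\circ:=\{(x_0,x_1,x_2,x_3)\in(\Lambda\cap\bT)^4\mid x_0x_2=\xi x_1x_3\},
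\]
and let $Y_\xi$ be its closure in $\Lambda^4$. We write $x_{i,j}$ for the $j$-th coordinate of $x_i$. For $j\in\{1,2,3\}$, let $q_j\in\Lambda\times\Lambda$ be the point $x_{0,j}=x_{1,j}=0$. Let $q_4$ be the point $x_0=\xi x_1$, at which $x_1=(\xi_2-\xi_3,\xi_3-\xi_1,\xi_1-\xi_2)$.

\begin{lem}
\label{split}
The map $(x_0,x_1)$ identifies $Y_\xi$ with the blow-up of $\Lambda\times\Lambda$ at $q_1,\dots,q_4$, which is a quartic del Pezzo surface. The maps $x_0,\dots,x_3$ are conic fibrations, with classes
\[
f_0,\qquad f_1,\qquad f_2=f_0+2f_1-\textstyle\sum E_j,\qquad f_3=2f_0+f_1-\sum E_j,
\]
where the $E_j$ are the exceptional curves. The same description holds in families.
\end{lem}

\begin{proof}
No two of the $q_j$ lie on a common ruling. The only curve of bidegree $(1,1)$ through $q_1,q_2,q_3$ is the diagonal, which misses $q_4$. The blow-up is therefore a del Pezzo surface.

Away from $q_4$, the equations of $Y_\xi^\circ$ are equivalent to $x_2=\xi x_1d$ and $x_3=x_0d$, where $d$ is the cross product of the vectors $\xi x_1$ and $x_0$. Over $q_4$ they define a curve. Since $Y^\circ_\xi$ is cut out by two equations in a smooth fourfold, it is integral. The coordinates of $\xi x_1d$ and of $x_0d$ have bidegrees $(1,2)$ and $(2,1)$, vanish at the four points $q_j$, and span the pencils $|f_2|$ and $|f_3|$. We thus get a morphism from the blow-up onto $Y_\xi$. It is a closed immersion because $x_2$ restricts to an isomorphism on each $E_j$.
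\end{proof}

\subsection{Twisting}
\label{sectwist}

Write $k'=k(\beta)$, and let $\overline\beta$ be the conjugate of $\beta$. Let $\rho$ be the homography of order $3$ that permutes $1,\beta,\overline\beta$ cyclically. Its conjugate is $\rho^{-1}$. Hence $\rho$ and $\Gal(k'/k)$ generate a group $\mathfrak S_3$ of automorphisms of the rational function field $k'(\theta)$. Set $\theta_j:=\rho^{j-1}(\theta)$ for $j\in\{1,2,3\}$. The fixed field is $k(t)$, where
\[
\frac1t=\frac1{\theta_1-1}+\frac1{\theta_2-1}+\frac1{\theta_3-1}.
\]
This cover is \'etale over $t=0$, where $\{\theta_1,\theta_2,\theta_3\}=\{1,\beta,\overline\beta\}$.

Let $r_0,r_2$ be the roots of $r^2-r+\beta t$, and let $r_1,r_3$ be those of $r^2-r+\overline\beta t$. They generate a biquadratic extension of $\overline k(t)$. Indeed, in characteristic $\neq 2$ the two discriminants have distinct simple zeros, and in characteristic $2$ the functions $\beta t$, $\overline\beta t$ and their sum have simple poles.

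Let $M:=k'(\theta,r_0,r_1)$ and $G:=\Gal(M/k(t))$. The field $k'$ is algebraically closed in $M$, and $G_0:=\Gal(M/k'(t))$ is isomorphic to $\Z/3\Z\times(\Z/2\Z)^2$. We view the indices $i\in\Z/4\Z$ of the $r_i$ as the vertices of a square, and label its edge $\{i,i+1\}$ by $i$. The group $G$ acts on this square through the full dihedral group of order~$8$. An element of $G$ lies outside $G_0$ if and only if it exchanges even and odd vertices, and if and only if it acts on the $\theta_j$ by a transposition.

For an edge $i$ and for $\{j,j',j''\}=\{1,2,3\}$, set
\[
c_{i,j}:=\frac{\theta_j+r_ir_{i+1}(1-\theta_j)}{(\theta_j-\theta_{j'})(\theta_j-\theta_{j''})},\qquad\xi_j:=\frac{c_{0,j}\,c_{2,j}}{c_{1,j}\,c_{3,j}}.
\]
The group $G$ permutes the $c_{i,j}$ according to its actions on the edges and on the indices $j$. One has $\sum_jc_{i,j}=0$, as the numerator is affine in $\theta_j$. At the point above $t=0$ where $\theta_1=r_0=r_1=1$ and $r_2=r_3=0$, the $c_{i,j}$ are units and $\xi_j=1/\theta_j$. There is therefore an open subset $U\subset\bP^1_k$ containing $t=0$ over which $M/k(t)$ is \'etale and the functions $c_{i,j}$ and $\xi_j-\xi_{j'}$ are units.

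Let $G$ act on $\Lambda^4$ by permuting the $x_{i,j}$ like the $c_{i,j}$. The equation $x_0x_2/c_0c_2=x_1x_3/c_1c_3$ of $Y^\circ_\xi$ is preserved. By Galois descent, $Y_\xi$ defines a smooth projective family $\sY\to U$, with a section given by $x_i=c_i$. Let $Y$ be its generic fiber, and let $Y^\circ\subset Y$ be the open subset defined by $Y_\xi^\circ$.

\begin{prop}
\label{type}
If $K/k(t)$ is linearly disjoint from $M$, then $Y_K$ is of type $(3,2)$. The function $\kappa:=\xi_2/\xi_1$ is a modulus, and it is transcendental over $k$.
\end{prop}

\begin{proof}
The Galois group acts on the geometric Picard group through $G$. Its normal subgroup $\Z/3\Z$ fixes $f_0$, $f_1$ and $E_4$, and permutes $E_1,E_2,E_3$ cyclically. It thus permutes transitively the three pairs that contain the classes $f_0+f_1-E_j-E_4$ for $j\leq 3$. The other two pairs, $\{f_0,f_2\}$ and $\{f_1,f_3\}$, are exchanged by $G$.

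The lines fixed by $\Z/3\Z$ are $E_4$, $f_0-E_4$, $f_1-E_4$ and $f_0+f_1-E_1-E_2-E_3$. They span the $\Z/3\Z$-invariant part of the Picard group over $\Q$. They form a quadrilateral, and the sums of two adjacent sides are the $f_i$. Since $G$ acts on the $f_i$ through a group of order $8$, it permutes these four lines transitively. Hence the Picard rank is $1$.

The conic fibration $x_{1,1}x_{0,2}/x_{1,2}x_{0,1}$ has class $f_0+f_1-E_1-E_2$, and its singular fibers lie over $0$, $\infty$, $1$ and $\kappa$. So $\kappa$ is a modulus. If it were algebraic over $k$, it would be fixed by $G_0$. Invariance under $\Z/3\Z$ would give $\kappa^3=1$. The element of $G_0$ that only exchanges $r_0$ and $r_2$ inverts each $\xi_j$, and would give $\kappa^2=1$. This is impossible as $\kappa\neq 1$.
\end{proof}

\subsection{Rationality constructions}

We use twice the theorem of Voskresenskii that two-dimensional tori are rational over any field \cite[\S 4.9]{Vos}.

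\begin{prop}
\label{rat}
The variety $Y\times\bP^2$ is $k(t)$-rational, and $Y$ is $k'(t)$-rational.
\end{prop}

\begin{proof}
Consider a second copy of $\bT^4$, with coordinates $u_i=(u_{i,j})_j$ indexed by the \emph{vertices} of the square. Let $G$ permute these coordinates. All the objects below descend to $k(t)$ by means of this action, and we use the same names for the descended objects. Write $\langle\,,\rangle$ for the standard bilinear form in three variables, and set
\[
W:=\{(u_i)\in\bT^4\mid\langle c_i,u_iu_{i+1}\rangle=0\text{ for all }i\}.
\]
The homomorphism $(u_i)\mapsto(u_iu_{i+1})$ has image $\{x_0x_2=x_1x_3\}$, and its kernel is the two-dimensional torus $T:=\{(\tau,\tau^{-1},\tau,\tau^{-1})\}$. The formula $x_i=c_iu_iu_{i+1}$ therefore makes $W$ a $T$-torsor over $Y^\circ$. In particular, $W$ is geometrically integral.

This torsor is generically trivial. Indeed, over the extension $k(t,r_0)$, of degree~$4$, it is trivialized by $u_0$. Over the extension $k(\theta)$, of degree $3$, the Galois group permutes the basis $(\tau_2/\tau_1,\ \tau_1/\tau_3)$ of the characters of $T$, so the torsor is generically trivial by Hilbert's Theorem 90. By restriction and corestriction, its class over the function field of $Y$ is killed by $4$ and by $3$. Hence $W$ is birational to $Y\times T$, and thus to $Y\times\bP^2$.

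To see that $W$ is rational, project each factor $\bT\subset\bP^2$ from the point $\one$. The target is the Weil restriction of a projective line from $k(t,r_0)$ to $k(t)$, which is rational. That the projection is birational on $W$ may be checked over $M$. Write $u_i=s_i\one+v_i$. Since $\langle c_i,\one\rangle=0$, the equations of $W$ become
\[
s_i\langle c_i,v_{i+1}\rangle+s_{i+1}\langle c_i,v_i\rangle+\langle c_i,v_iv_{i+1}\rangle=0\qquad(i\in\Z/4\Z).
\]
This system is linear in the $s_i$, with determinant $\prod_i\langle c_i,u_{i+1}\rangle-\prod_i\langle c_i,u_i\rangle$. It suffices to show that the determinant does not vanish identically on $W$. On $T\subset W$, it is equal to
\[
\langle c_1,\tau\rangle\langle c_3,\tau\rangle\langle c_0,\tau^{-1}\rangle\langle c_2,\tau^{-1}\rangle-\langle c_0,\tau\rangle\langle c_2,\tau\rangle\langle c_1,\tau^{-1}\rangle\langle c_3,\tau^{-1}\rangle.
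\]
The quadratic forms $\tau_1\tau_2\tau_3\langle c_i,\tau^{-1}\rangle$ are irreducible, as no $c_{i,j}$ is zero. If the expression vanished, unique factorization would give $\{c_1,c_3\}=\{c_0,c_2\}$ in $\bP^2$, hence $\xi=\one$, which is false. This proves the first assertion.

Over $k'(t)$, the Galois group preserves the set of even vertices. The map $(u_0,u_2)$ then induces a morphism from $Y^\circ$ to the two-dimensional torus $(\bT\times\bT)/T$. Over $M$, this morphism is $u_2/u_0=(c_0/c_1)(x_1/x_0)$. It is birational, since a general value $w$ of $x_1/x_0$ determines $x_0$ through the linear equations $\langle\one,x_0\rangle=\langle w,x_0\rangle=0$. This proves the second assertion.
\end{proof}

\subsection{Base change}
\label{secbase}

We now prove Theorem \ref{main} for $k$ perfect. Blow up $\sY$ along its section. The result extends to a smooth projective threefold $Z\to\bP^1_k$, by resolution of singularities (due to Cossart and Piltant \cite{CP} in positive characteristic; their resolution is projective and does not modify the regular locus). Set $\Sigma:=\bP^1_k\setminus U$. Recall that $\Sigma$ does not contain the point $t=0$.

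Let $p$ be the characteristic of $k$ and set $m:=n-2$. Fix a separable monic polynomial $A(\lambda)$ of degree $m+1$ over the prime field, and an integer $d\geq m+1$ that is invertible in $k$. If $p=0$, we take $A$ split and $d$ even. Let $a$ be the class of $\lambda$ in the \'etale algebra $R:=k[\lambda]/(A)$, and let $B\subset\bP(R)\times\bP^1_k$ be the hypersurface $\{\Tr_{R/k}((\lambda-a)y^d)=0\}$. Over $\overline k$, its equation is
\[
\sum_{i=0}^m(\lambda-a_i)y_i^d=0,
\]
where the $a_i$ are the roots of $A$. Thus $B$ is smooth and birational to $\bP^m_k$, and $\lambda:B\to\bP^1_k$ is smooth away from the $a_i$. Set $K:=k(B)$. By adjunction, $\omega_B=\sO(d-m-1,-1)$. There is therefore a non-zero top form $\eta$ on $B$ whose polar divisor is at most that of $\lambda$. Consequently,
\begin{equation}
\label{eta}
\ord_v(\eta)\geq\min(0,v(\lambda))\quad\text{for all divisorial valuations $v$ of $K$.}
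\end{equation}

For $\nu\geq 1$, define a map $\varphi:\bP^1_k\to\bP^1_k$ by $t=\varphi(\lambda)$, where
\[
\frac1t=\lambda+A(\lambda)^{-p\nu}\quad\text{if }p>0,\qquad\qquad\frac1t=\lambda^\nu+b\quad\text{if }p=0,
\]
with $b\in k$ general. In both cases, $\varphi$ is \'etale over $\Sigma$ and $\varphi(a_i)\notin\Sigma$ for all $i$. Hence $\varphi\circ\lambda:B\to\bP^1_k$ is smooth over $\Sigma$. As $Z\to\bP^1_k$ is smooth over $U$, the fiber product
\[
X_\nu:=Z\times_{\bP^1_k}B
\]
is a smooth projective variety of dimension $n$. It is geometrically integral, with function field $L:=K(Y_K)$. By Proposition \ref{rat}, it satisfies (i) and (ii) of Theorem~\ref{main}.

To prove the remaining assertions, we may assume that $k$ is infinite: if it is finite, we replace it with the union of its extensions of odd degree. The intersection of $\overline k(B)$ and $\overline kM$ defines a cover of $\bP^1_{\overline k}$ that is \'etale both over $U$ and over $\Sigma$, and is therefore trivial. Since $B$ is geometrically integral, it follows that $K$ is linearly disjoint from $M$ over $k(t)$. By Proposition \ref{type}, $Y_K$ is of type $(3,2)$.

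Let $L_0\subset L$ be as in Theorem \ref{height}. Let $c>0$ be the ratio of the degrees of the functions $\kappa$ and $t$ on the curve with function field $M$. It does not depend on $\nu$, and $h(\kappa)=c\,h(t)=c\deg(\varphi)h(\lambda)$. On the other hand, (\ref{deford}) and (\ref{eta}) give $\delta_{L/K}\leq\delta_{L/k}+h(\lambda)$. Theorem \ref{height} thus yields
\begin{equation}
\label{final}
\Big(\frac{c\deg(\varphi)}{48}-1\Big)h(\lambda)\leq\delta_{L/k}.
\end{equation}

Take $\nu$ so large that $c\deg(\varphi)\geq 48$, and suppose that $L=L_0(\tau)$. Since $\delta_{L/k}=-2$, inequality (\ref{final}) cannot hold. So $K$ is algebraic over $L_0$, that is, $K\subset L_0$. Then $Y_{K^{\perf}}$ is birational to the product of a curve of genus $0$ and of $\bP^1$, which contradicts Lemma \ref{links}. Hence $X_\nu$ is not $k$-ruled.

Finally, fix a function field $L$ with transcendence basis $z_1,\dots,z_n$, and let $L_i\subset L$ be generated over $k$ by the $z_j$ with $j\neq i$. Under any isomorphism $k(X_\nu)\simeq L$, the function $\lambda$ is transcendental over some $L_i$. For $L_0=L_i$, one has $h(\lambda)\geq 1$, and (\ref{final}) bounds $\deg(\varphi)$ in terms of $L$ and of the $z_j$. A given birational class therefore contains only finitely many of the $X_\nu$.

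\subsection{Imperfect fields}
\label{secimperfect}

Let $k$ be an arbitrary field of characteristic $p>0$. Carry out the construction for $k'k^{\perf}/k^{\perf}$. The threefold $Z\to\bP^1$ and the birational maps of Proposition \ref{rat} descend to $k_1:=k^{1/p^e}$ for some $e\geq 0$. As $B$ and $\varphi$ are defined over $\bF_p$, all the $X_\nu$ descend to $k_1$, and they satisfy (i) and (ii) with respect to $k'k_1/k_1$. For $\nu$ large they are not $k_1$-ruled, and they lie in infinitely many birational classes, because this is so over $k^{\perf}$. Raising to the power $p^e$ is an isomorphism from $k'k_1/k_1$ onto $k'/k$. Transporting the $X_\nu$ along it completes the proof of Theorem \ref{main}.\qed

\section{Examples of real varieties}
\label{secreal}

We take $k=\R$ and $\beta=\sqrt{-1}$, and we determine the real locus of $X_\nu$ for a suitable choice of $b$.

\begin{lem}
\label{sphere}
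The real locus of the fiber $\sY_0$ of $\sY$ at $t=0$ is a sphere.
\end{lem}

\begin{proof}
At the point above $t=0$ considered in \S\ref{sectwist}, complex conjugation exchanges $\theta_2$ with $\theta_3$, $r_0$ with $r_1$, and $r_2$ with $r_3$. It thus fixes the edge $0$ and exchanges the edges $1$ and $3$. So $x_0$ is a real conic fibration on $\sY_0$, over a real projective line. Among its four singular fibers, those above $x_{0,2}=0$ and $x_{0,3}=0$ are conjugate, and the other two are real. In each singular fiber, the component $E_j$ is contracted by $x_1$ and the other component is contracted by $x_3$. The two real singular fibers therefore consist of conjugate lines. It follows that $\sY_0(\R)$ is a circle bundle over an arc, with the two extreme fibers collapsed to points, hence a sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainreal}]
The fiber of $Z$ at $t=0$ is the blow-up of $\sY_0$ at a real point. By Lemma \ref{sphere}, its real locus is diffeomorphic to $\bP^2(\R)$. By Ehresmann's theorem, $Z(\R)\to\bP^1(\R)$ is a trivial fibration over a small interval $I$ around $t=0$.

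The $a_i$ are real and $d$ is even, so that $\sum y_i^d$ does not vanish on $\bP^m(\R)$. Hence $B(\R)\simeq\bP^m(\R)$, and $\lambda=\sum a_iy_i^d/\sum y_i^d$ is bounded on $B(\R)$. Fix $\nu$ as in \S\ref{secbase}. The only constraint on $b$ was to avoid a finite set, and we may take it so large that $t=1/(\lambda^\nu+b)$ maps $B(\R)$ into $I$. Then $X_\nu(\R)$ is diffeomorphic to $\bP^2(\R)\times\bP^{n-2}(\R)$. The other properties of $X_\nu$ were proved in \S\ref{secbase}.
\end{proof}

\end{document}
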